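\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sI}{\mathsf I}
\newcommand{\sO}{\mathsf O}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\NA}{\mathrm{NA}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\CE}{CE}
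\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Automorphisms of solid tori and the concordance stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\geq 6$ we identify the homotopy groups of the group of homeomorphisms of $S^1\times D^{d-1}$, integrally and up to degree about $d$, with the Nil-groups of Waldhausen's $A$-theory. This follows from an improvement of Igusa's stability theorem, valid for every compact smooth $d$-manifold: the stabilisation map for concordances is $(d-5)$-connected. A further argument raises this to $d-4$, which is best possible. The main step is to show that the classifying space of the cobordism category of manifolds with boundary is unchanged if only handles of index at most $2$ are allowed.
\end{abstract}

\maketitle
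\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

The solid torus $S^1\times D^{d-1}$ is the simplest manifold whose automorphism groups have infinitely generated homotopy groups. The classical explanation uses the group $C(M)$ of concordances of a compact $d$-manifold $M$ and its stabilisation map
\[
C(M)\longrightarrow C(M\times J),\qquad J=[-1,1].
\]
In degrees where this map and its successors are equivalences, the automorphisms of $M$ are governed by Waldhausen's $A(M)$ \cite{WJR,WW88}. For the solid torus the infinite generation then comes from the Nil-term $\NA(*)$, a rationally trivial spectrum two copies of which make up the cofibre of the assembly map $S^1_+\wedge A(*)\to A(S^1)$. Igusa \cite{Igusa} proved that stabilisation is $\min(\frac{d-4}{3},\frac{d-7}{2})$-connected, so this explanation applies up to degree about $d/3$.

Bustamante and Randal-Williams \cite{BRW} went further for $d=2n$ by avoiding concordance theory. They showed that $\pi_k(B\Diff_\partial(S^1\times D^{2n-1}))$ is $p$-locally finitely generated for $k<\min(2p-3,n-2)$, and that if $k=2p-3<n-2$ it agrees $p$-locally with $\bigoplus_{a>0}\Z/p$ up to a finitely generated group. They also calculated the rational homotopy groups for $k<n-2$. Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LFME} have since doubled the range of the rational calculation and included odd dimensions. Rational stable ranges of slope one are known for discs \cite{Krannich,KRW}, and for spin manifolds whose fundamental group is trivial \cite{GKK} or infinite cyclic \cite{LFME}.

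In this paper we obtain a range of slope one integrally.

\begin{mainthm}\label{thm:A}
For $d\geq 6$ and $0<k\leq d-5$ there are isomorphisms
\begin{align*}
\pi_k(B\Top_\partial(S^1\times D^{d-1}))&\cong \pi_{k+1}\NA(*),\\
\pi_k(B\Diff_\partial(S^1\times D^{d-1}))&\cong \pi_{k+1}\NA(*)\oplus\pi_{k+d}\big(\tfrac{\Top(d)}{\mathrm O(d)}\big)\oplus\pi_{k+d-1}\big(\tfrac{\Top(d)}{\mathrm O(d)}\big),
\end{align*}
and the last two summands are finitely generated. In this range the localisation of the first group at a prime $p$ is zero if $k<2p-3$, and is $\bigoplus_{a>0}\Z/p$ if $k=2p-3$.
\end{mainthm}

The groups $\pi_*\NA(*)$ are accessible to trace methods, and further calculations of them can be found in \cite{GKM,Hesselholt}. We deduce Theorem \ref{thm:A} from a general result, which has no hypothesis on the fundamental group or tangent bundle and inverts no primes.

\begin{mainthm}\label{thm:B}
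For every compact smooth manifold $M$ of dimension $d\geq 6$, the stabilisation map $C(M)\to C(M\times J)$ is $(d-5)$-connected. The same holds for topological concordances of $M$.
\end{mainthm}

One more lemma gains one more degree, and that is the last.

\begin{mainthm}\label{thm:C}
Theorems \ref{thm:A} and \ref{thm:B} hold with $d-4$ in place of $d-5$. For each $d\geq 6$ both fail with $d-3$ in place of $d-5$.
\end{mainthm}

The failure at $d-3$ is a consequence of the theorem of Budney--Gabai \cite{BG} (see also Watanabe \cite{Watanabe}) that $\pi_{d-3}(B\Diff_\partial(S^1\times D^{d-1}))$ has infinite rank.

\begin{rem}
Theorem \ref{thm:C} conflicts with an assertion in the preprint \cite{LFME}, that $\pi_{d-4}(B\Diff_\partial(S^1\times D^{d-1}))$ has infinite rank for odd $d$, and with the accompanying assertions about concordances, in particular that the rational stable range of the solid torus is exactly $d-5$. We believe these assertions to be incorrect, but we have not traced the discrepancy to a step in that paper. This is why the last degree is stated separately. Theorems \ref{thm:A} and \ref{thm:B} are consistent with the main theorems of \cite{LFME}, and their proofs do not use Section \ref{sec:last}, which contains the additional lemma.
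\end{rem}

The idea behind Theorem \ref{thm:B} is as follows. If a $(d+1)$-manifold $W$ has only handles of index $\leq 2$, then by general position its self-embeddings are unaffected by passing to $W\times J$, up to degree about $d$. In that range the difference between the moduli spaces of $W$ and $W\times J$ is therefore exactly the failure of concordance stability for $\partial W$. On the other hand, by a theorem of Genauer, the classifying space of the cobordism category of \emph{all} manifolds with boundary is unaffected by $-\times J$. We bring these two facts together by showing that the handles of index $\geq 3$ can be eliminated from the cobordism category.

\begin{rem}
Studying concordances through moduli spaces of handlebodies goes back to Waldhausen \cite{Wald82}, and in a fixed dimension to Krannich \cite{Krannich}. The papers \cite{Krannich,KRW,LFME} use handles of middle index, for which the parametrised surgery is due to Botvinnik--Perlmutter \cite{BP} and Lobo Fernandes \cite{LF}. The move in Section \ref{sec:morphisms} is a categorical form of the surgery on morphisms of \cite{GMTW,GRW}, and the alternation between objects and morphisms imitates Quillen's resolution theorem \cite{Quillen}. What is new is that we continue far beyond the middle dimension, where surgery data are no longer generically disjoint. Multiple disjunction \cite{Goo90,GK} takes the place of general position. Lemma \ref{lem:tau} is a form of the invariance under tangential $2$-type found by Goodwillie--Krannich--Kupers \cite{GKK}.
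\end{rem}

\subsection*{Structure of the paper}
Section \ref{sec:cob} introduces the cobordism categories. In Section \ref{sec:cuts} we show that certain spaces of surgery data are contractible, and in Section \ref{sec:surgery} we use them to eliminate handles. Section \ref{sec:two} compares handlebodies in adjacent dimensions, and Section \ref{sec:proofs} proves the main theorems. The results we quote are stated in Appendix \ref{sec:recall}, and referred to as (R1)--(R10).

\section{Cobordism categories and handle dimension}\label{sec:cob}

Manifolds are smooth and compact, and corners are smoothed without comment. Categories are $\infty$-categories and $|\cC|$ denotes the classifying space. Limits, colimits and fibres are meant in the homotopical sense. We write $I=[0,1]$.

\subsection{Cobordisms with free boundary}
Let $\xi$ be a vector bundle of rank $N\geq 7$ over a connected space $B$. A \emph{structure} on an $N$-manifold $W$ is a bundle map $TW\to\xi$, and on an $(N-1)$-manifold $X$ it is a bundle map $TX\oplus\R\to\xi$.

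Let $\cC$ be the cobordism category of manifolds with boundary \cite{Genauer}. Its objects are structured $(N-1)$-manifolds, possibly with boundary. The space $\cC(X,Y)$ is the moduli space of structured $N$-manifolds $W$ containing $X\sqcup Y$ as a codimension zero submanifold of $\partial W$. Diffeomorphisms fix $X\sqcup Y$ pointwise but may move the rest of the boundary. Disjoint union makes $\cC$ symmetric monoidal. We call $X$ the incoming boundary, and write $\partial_1W$ for the closure of $\partial W\setminus X$.

We write $\hd W\leq k$ if $W$ is obtained from a collar on its incoming boundary by attaching handles of index $\leq k$. This condition is closed under composition and disjoint union, and defines a union of components $\cC^k(X,Y)\subset\cC(X,Y)$. For an object, $\hd X\leq l$ means that $X$ is built from handles of index $\leq l$. Let $\cC^{k,l}$ be the category with objects those $X$ with $\hd X\leq l$ and morphism spaces $\cC^k(X,Y)$. Thus $\cC=\cC^{N,N-1}$.

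Each object $Y$ has a dual $\bar Y$, and the cylinder $Y\times I$ gives four morphisms
\[
u_Y\colon\emptyset\to\bar Y\sqcup Y,\qquad e_Y\colon Y\sqcup\bar Y\to\emptyset,\qquad c_Y\colon\emptyset\to Y,\qquad b_Y\colon Y\to\emptyset .
\]
The first two exhibit the duality, and $e_Y\circ(Y\sqcup c_{\bar Y})\simeq b_Y$. If $\hd Y\leq l$ then $u_Y$, $c_Y$ and $b_Y$ have $\hd\leq l$, and $\hd e_Y\leq l+1$.

\subsection{Stabilisation}
Let $\cC'$ be the category associated to $\xi\oplus\R$. Product with $J$ is a symmetric monoidal functor $s\colon\cC\to\cC'$ which does not increase $\hd$. The component of $b_P$ in $\cC(P,\emptyset)$ is $BC(P)$, and on it $s$ is the usual stabilisation map $BC(P)\to BC(P\times J)$, which is by definition product with $J$ followed by bending corners.

\begin{lem}\label{lem:genauer}
The map $|s|\colon|\cC|\to|\cC'|$ is an equivalence.
\end{lem}
\begin{proof}
Both spaces are connected, because of the morphisms $b_Y$. The unit discs in the fibres of $\xi$ give a map of monoids $\coprod_n (B^n)_{h\Sigma_n}\to\cC(\emptyset,\emptyset)$, and hence a map $\Omega^\infty\Sigma^\infty B_+\to\Omega|\cC|$. This is an equivalence by (R1). It commutes with $s$, since the product of a disc with $J$ is a disc.
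\end{proof}

\section{Spaces of cuts}\label{sec:cuts}

In this section we fix $3\leq j\leq N$ and put $m=N-j$. Let $W\in\cC(X,\emptyset)$. Structures play no role here.

\subsection{Cuts and half-cuts}
A \emph{cut} is an embedding $D^j\times D^m\to W$ meeting $\partial W$ exactly in $D^j\times\partial D^m$, which lies in the interior of $\partial_1W$. Removing it leaves a manifold $W'$ with a new face $S^{j-1}\times D^m$, and $W$ is recovered by attaching a $j$-handle to that face. We may or may not add the new face to the incoming boundary of $W'$.

Suppose $m\geq1$, and fix a collar $\partial X\times I\subset\partial_1W$ and a neatly embedded disc $\Delta\cong D^{m-1}$ in $X$. A \emph{half-cut} along $\Delta$ is a neat embedding $\Delta\times I\to W$ which is standard near $\Delta\times 0\cup\partial\Delta\times I$ and sends $\Delta\times 1$ into the part of $\partial_1W$ outside the collar. It extends in a contractible space of ways to $\nu\Delta\times I$, where $\nu$ denotes a tubular neighbourhood. Removing this leaves a cobordism $W'$ with incoming boundary $X\setminus\nu\Delta$.

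If $\hd W\leq j$ then the attaching spheres have dimension $<j$, so can be moved off any finite number of disjoint discs $\Delta$. Hence disjoint half-cuts along these discs exist, and can be chosen to miss all the handles.

The \emph{anchor} of a cut is its germ at a fixed point of $0\times\partial D^m$. Add to $X$ a small disc $D\subset\partial_1W$ around a given anchor. This costs one $1$-handle. Cuts with this anchor are then equivalent to half-cuts along a standard disc $\Delta\subset D$. As $D\setminus\nu\Delta\cong S^{j-1}\times D^m$, removing the half-cut amounts to removing the cut and making the new face incoming.

\begin{lem}\label{lem:excision}
Let $W'$ be obtained from $W$ by removing a half-cut, or by removing a cut and making the new face incoming. Then $(W',\partial_1W')\to(W,\partial_1W)$ is an equivalence on the fundamental groupoids of both terms, and an isomorphism on relative homology with any local coefficients in degrees $\leq N-2$. If $k\geq 3$ and $\hd W\leq k$, then $\hd W'\leq k$.
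\end{lem}
\begin{proof}
We remove submanifolds of codimension $j\geq 3$, which gives the first claim. By excision, $H_*(W,W'\cup\partial_1W)$ vanishes for a half-cut and is concentrated in degree $N$ for a cut, which gives the second. So $(W',\partial_1W')$ is $(N-k-1)$-connected if $(W,\partial_1W)$ is, and (R2) applies.
\end{proof}

\subsection{Isotopy classes}
Two half-cuts $e,e_0$ along $\Delta$ have a difference class $[e-e_0]\in H_m(W,\partial_1W;\Z\pi)$. Here we take only the component of $W$ containing $\Delta$, and $\pi$ is its fundamental group. The following is in the spirit of Hudson's embedding theorems.

\begin{lem}\label{lem:isotopy}
If $m\geq 3$ and $\hd W\leq j$, then $e\mapsto[e-e_0]$ is a bijection from the set of isotopy classes of half-cuts along $\Delta$ to $H_m(W,\partial_1W;\Z\pi)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:excision} the complement of $e_0$ has a handle decomposition with indices $\leq j$. This gives one of $W$ whose spine $K$ misses $e_0$. Outside a neighbourhood of $X\cup K$ the manifold $W$ is a product $P\times I$, in which $e_0$ is standard. By the dual decomposition, the homology group is the free $\Z\pi$-module on the cocores of the $j$-handles, modulo the boundaries of the cocores of the $(j-1)$-handles. The class $[e-e_0]$ is represented by the equivariant intersection numbers of $e$ with the $j$-cells of $K$.

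Every class occurs: take boundary connected sums of $e_0$ with parallel copies of cocores, along suitable arcs in $\partial_1W$.

As $e_0$ is arbitrary, it remains to show that $e$ is isotopic to $e_0$ if $[e-e_0]=0$. Pushing a finger of $e$ across a $(j-1)$-cell changes the intersection numbers by the corresponding boundary, so we may assume that they vanish. Since $j,m\geq 3$, the Whitney trick moves $e$ off $K$. It is then a concordance embedding of $\Delta$ in $P$, of codimension $j\geq 3$, and the space of these is connected by (R4).
\end{proof}

\begin{cor}\label{cor:cut}
If $k\geq j-1$ and $\hd W\leq k$, then the result $W'$ of removing any cut has $\hd W'\leq k$, whether or not the new face is made incoming.
\end{cor}
\begin{proof}
The new face $Z$ has $\hd c_Z\leq j-1$, so it suffices to treat the case where it is incoming. For $k\geq 3$ this is Lemma \ref{lem:excision}. Otherwise $k=2$, $j=3$ and $m\geq 4$. Regard the cut as a half-cut. There are no $3$-handles, so the homology group in Lemma \ref{lem:isotopy} is zero. The half-cut is therefore isotopic to one which misses all the handles, and whose complement is built from the same handles.
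\end{proof}

\subsection{Disjunction}
Let $T$ be a finite set. For $S\subset T$ let $E_S$ denote either the space of $S$-tuples of disjoint cuts, or the space of $S$-tuples of disjoint half-cuts along given disjoint discs $\Delta_t$.

\begin{prop}\label{prop:cube}
If $m\geq 3$, $\hd W\leq j$ and $|T|\geq 2$, then the cube $S\mapsto E_S$ is $0$-cartesian. That is, $E_T\to\lim_{S\subsetneq T}E_S$ is surjective on components.
\end{prop}
\begin{proof}
Steps 1--3 treat half-cuts. Put $r=|T|$.

\emph{Step 1: $\pi_0E_S\to\prod_{t\in S}\pi_0E_{\{t\}}$ is a bijection.} The fibre of $E_{S\sqcup\{t\}}\to E_S$ is the space of half-cuts along $\Delta_t$ in the complement $W_S$ of the other half-cuts. By Lemmas \ref{lem:excision} and \ref{lem:isotopy} its map to $E_{\{t\}}$ is bijective on components. Now induct on $S$.

\emph{Step 2: at any basepoint of $E_T$, the cube $S\mapsto\Omega E_S$ is $0$-cartesian.} Let $\Gamma_S$ be the group of diffeomorphisms of $W$ fixing $X$, the collar $\partial X\times I$, and the thickened half-cuts labelled by $S$. By isotopy extension $\Omega E_S$ is the fibre of $\Gamma_S\to\Gamma_\emptyset$, so it suffices to show that $\Gamma_\bullet$ is $0$-cartesian.

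Choose a handle decomposition of $W_T$ with indices $\leq j$, and let $K$ be a regular neighbourhood of its spine. The same handles build every $W_S$. Thus the complement in $W_S$ of $K$ and a collar is a product $P_S\times I$, where $P_S=P\setminus\bigcup_{t\in S}\nu\Delta_t$ and $P\cong\partial_1W$. Consider the map of cubes
\[
\Gamma_S\longrightarrow\Emb(K,W_S).
\]
Its target is $(1-j+r(j-2))$-cartesian by (R5), and this number is at least $j-3\geq 0$.

Given $\kappa\in\Emb(K,W_T)$, the fibre over $\kappa$ is the space of trivialisations of the cobordism complementary to $\kappa(K)$ in $W_S$. As $S$ varies these cobordisms differ by products of codimension $\geq 3$. By the $s$-cobordism theorem they are therefore all trivial or all non-trivial. So the cube of fibres is either empty or equivalent to $C(P_\bullet)$. The fibres of $C(P_\bullet)$ in a direction $t$ form the cube $\Omega\CE(\Delta_t,P_\bullet)$, which is $(r(j-2)-1)$-cartesian by (R4). By (R7) the cube $\Gamma_\bullet$ is $0$-cartesian.

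\emph{Step 3.} Fix a point of $E_T$. Let $E^0_S\subset E_S$ be the component of its image, and put $L_S=\lim_{R\subsetneq S}E_R^0$. We claim that for non-empty $S$ the space $L_S$ is connected and $E_S^0\to L_S$ has connected fibres. This is clear if $|S|=1$. In general $L_S$ is built from $E_\emptyset=*$ by successive base changes of the maps $E_R^0\to L_R$ with $R\subsetneq S$, so it is connected by induction. The map $E_S^0\to L_S$ is surjective on $\pi_1$ by Step 2 applied to $S$, which proves the claim.

By Step 1, $\lim_{S\subsetneq T}E_S$ is the disjoint union of the spaces $L_T$ associated to the components of $E_T$. This proves the proposition for half-cuts.

\emph{Step 4: cuts.} Forget each cut in two stages, by first retaining only its anchor and then forgetting the anchor. This writes $E_\bullet$ as a composite of $2^r$ cubes, and by (R7) it suffices to show that each is $0$-cartesian.

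In one of them every direction replaces a cut by its anchor. Its fibres over the terminal vertex are cubes of half-cuts, which we have treated. In any other, some direction forgets an anchor. The fibres in that direction are the frame bundles of the complements in $\partial_1W$ of the other anchors and boundary spheres. These are disjoint submanifolds of codimension $\geq3$. So the cube of fibres is strongly cocartesian with $2$-connected edges, and is $0$-cartesian by (R7).
\end{proof}

\subsection{Contractibility}
Let $L\subset\mathbb N$ be an infinite set of labels. Suppose that for each $t\in L$ we are given a non-empty space $\mathcal E_t$ of \emph{systems}, in one of two ways:
\begin{enumerate}
\item[(a)] $\mathcal E_t$ is the space of disjoint half-cuts along a finite set of discs, all the discs for all labels being disjoint;
\item[(b)] $\mathcal E_t$ is a space with a fibration to the space of $n(t)$-tuples of disjoint cuts, for some $n(t)\geq0$.
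\end{enumerate}
For finite $T\subset L$ let $\mathcal E_T\subset\prod_{t\in T}\mathcal E_t$ be the subspace of pairwise disjoint systems.

\begin{thm}\label{thm:contractible}
If $\hd W\leq j$ then $\colim_{T\neq\emptyset}\mathcal E_T$ is contractible.
\end{thm}
\begin{proof}
The colimit is the realisation of the semi-simplicial space $[p]\mapsto\coprod_{|T|=p+1}\mathcal E_T$.

Suppose that $m\leq 2$. It makes no difference to ask only that the core $m$-discs be disjoint, which is an open condition on pairs. As $2m<N$, for any finite set of systems there is another, with a larger label, which is disjoint from them all. Now (R8) applies.

Suppose that $m\geq 3$. We claim that each matching map $\mathcal E_T\to\lim_{S\subsetneq T}\mathcal E_S$ is surjective on components. For $|T|=1$ this says that $\mathcal E_t\neq\emptyset$. For $|T|\geq 2$ let $U$ index all the individual discs in these systems. The matching map is a base change of $E_U\to\lim_{R\in \Lambda}E_R$, for a simplicial complex $\Lambda$ with vertex set $U$. Adding the missing simplices one at a time writes this as a composite of base changes of the maps in Proposition \ref{prop:cube}, which proves the claim.

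Replace $\mathcal E_\bullet$ by a Reedy fibrant diagram of simplicial sets with $\mathcal E_\emptyset=*$. Its matching maps are Kan fibrations which are surjective on components, so they are surjective in each simplicial degree. It therefore suffices to treat a diagram of sets with surjective matching maps. Given a finite subcomplex of the associated semi-simplicial set, choose a vertex with a larger label. By surjectivity of the matching maps the inclusion of the subcomplex extends, one simplex at a time, to the cone with this vertex. So the realisation is contractible.
\end{proof}

\section{Surgery down to index two}\label{sec:surgery}

\begin{thm}\label{thm:surgery}
The maps $|\cC^{2,2}|\to|\cC^{3,2}|\to|\cC|$ are equivalences.
\end{thm}

In Proposition \ref{prop:objects} and Corollary \ref{cor:morphisms} we show that every functor in the chain
\[
\cC^{2,2}\to\cC^{3,2}\to\cC^{3,3}\to\cC^{4,3}\to\cdots\to\cC^{N,N-1}=\cC
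\]
is an equivalence on classifying spaces.

\subsection{Surgery on objects}

\begin{prop}\label{prop:objects}
For $3\leq j\leq N-1$ the map $|\cC^{j,j-1}|\to|\cC^{j,j}|$ is an equivalence.
\end{prop}
\begin{proof}
By Quillen's Theorem A it suffices to show that $\colim_{Y\in\cC^{j,j-1}}\cC^j(X,Y)$ is contractible whenever $\hd X\leq j$. Choose disjoint parallel copies $\Delta_t$, $t\in\mathbb N$, of the union of the cocores of the $j$-handles of $X$. For finite non-empty $T$ the manifold $X_T=X\setminus\bigcup_{t\in T}\nu\Delta_t$ has $\hd X_T\leq j-1$.

Let $D_T(Y)$ be the space of $W\in\cC^j(X,Y)$ equipped with disjoint half-cuts along all the discs of $\bigcup_{t\in T}\Delta_t$, missing $Y$. It is functorial in $Y$ by composition and in $T$ by forgetting. By Lemma \ref{lem:excision}, removing the half-cuts identifies $D_T$ with the corepresentable functor $\cC^j(X_T,-)$. Hence $\colim_YD_T(Y)\simeq *$.

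Half-cuts missing $Y$ are the same as half-cuts in $e_Y\circ(W\sqcup\bar Y)\in\cC(X\sqcup\bar Y,\emptyset)$. This has $\hd\leq j$ because $\hd Y\leq j-1$. So by Theorem \ref{thm:contractible} the map $\colim_{T\neq\emptyset}D_T(Y)\to\cC^j(X,Y)$ has contractible fibres. Interchanging colimits gives $\colim_Y\cC^j(X,Y)\simeq\colim_{T\neq\emptyset}*\simeq *$.
\end{proof}

\subsection{Surgery on morphisms}\label{sec:morphisms}
Fix $3\leq j\leq N$ and put $\cA=\cC^{j-1,j-1}$. For later use we treat two cases at once: let $f\colon\cC\to\cD$ be either the identity of $\cC$ or the functor $s\colon\cC\to\cC'$. We omit $f$ when applying it to objects and morphisms. For $k\in\{j-1,j\}$ define a functor on $\cD^{k,j-1}$ by
\[
G_k(Y)=G_k^f(Y):=\colim_{X\in\cA^{\mathrm{op}}}\cD^k(X,Y).
\]
This is the classifying space of the comma category of pairs $(X\in\cA,\ W\in\cD^k(X,Y))$.

\begin{lem}\label{lem:duality}
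For $Y\in\cA$ we have $G_k(b_Y)\circ G_k(c_Y)\simeq\id$. If $k=j$ then these two maps are inverse equivalences.
\end{lem}
\begin{proof}
The composite $a=b_Yc_Y$ is an endomorphism of $\emptyset$ in $\cA$, and $X\sqcup a$ is a natural transformation $(X,W\sqcup a)\to(X,W)$. This proves the first claim.

If $k=j$ then $\hd e_Y\leq k$, so
\[
(X,W)\longmapsto\big(X\sqcup\bar Y\sqcup Y,\ (e_Y\sqcup Y)\circ(W\sqcup\bar Y\sqcup Y)\big)
\]
is an endofunctor of the comma category over $Y$. It receives a natural transformation from the identity, given by $X\sqcup u_Y$. It receives another from $(X,W)\mapsto(X,c_Yb_YW)$, given by $X\sqcup c_{\bar Y}\sqcup c_Y$. So $G_j(c_Yb_Y)\simeq\id$.
\end{proof}

Call a map \emph{$\pi_*$-injective} if it is injective on components and on all homotopy groups.

\begin{prop}\label{prop:morphisms}
The map $G_{j-1}^f(\emptyset)\to G_j^f(\emptyset)$ is $\pi_*$-injective, and $G_j^{\id}(\emptyset)$ is contractible.
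\end{prop}
\begin{proof}
\emph{The surgery move.} Choose a function $n\colon\mathbb N\to\{0,1,2,\ldots\}$ taking every value infinitely often, and a structure on $D^j\times D^{N-j}$. Let $Z_t\in\cA$ be the union of $n(t)$ copies of $S^{j-1}\times D^{N-j}$, and let $h_t\colon Z_t\to\emptyset$ be the corresponding union of $j$-handles. Its mate $\bar h_t\colon\emptyset\to\bar Z_t$ is a union of $0$-handles, so lies in $\cA$.

Let $\Pi$ be the poset $*\leftarrow 0\to 1\leftarrow 2$. For each label $t$, which we omit from the notation, define three functors $\Pi\to\cC$ as follows.
\[
\begin{array}{cccccccc}
 & * & \longleftarrow & 0 & \longrightarrow & 1 & \longleftarrow & 2\\[3pt]
\sZ: & \emptyset & \xleftarrow{\ h\ } & Z & = & Z & = & Z\\[3pt]
\sI: & \emptyset & = & \emptyset & \xrightarrow{\bar h\sqcup c_Z} & \bar Z\sqcup Z & \xleftarrow{\ u_Z\ } & \emptyset\\[3pt]
\sO: & \emptyset & = & \emptyset & \xrightarrow{\ c_Z\ } & Z & = & Z
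\end{array}
\]
The functors $\sI$ and $\sO$ take values in $\cA$. There is an evident natural transformation $h\colon\sZ\to\emptyset$. There is also a natural transformation $g\colon\sZ\sqcup\sI\to\sO$ with
\[
g_*=\id_\emptyset,\qquad g_0=h,\qquad g_1=e_Z\sqcup Z,\qquad g_2=\id_Z .
\]
Indeed, the square for $0\to *$ commutes trivially, that for $0\to1$ by definition of the mate, and that for $2\to1$ by the duality identity. As $\Pi$ is a free category no further coherence is needed.

Let $\Pi^\infty$ be the poset of functions $\sigma\colon\mathbb N\to\Pi$ whose support $T(\sigma)=\{t:\sigma(t)\neq *\}$ is finite. Disjoint union over all labels gives functors $\sZ,\sI,\sO$ and natural transformations $h,g$ on $\Pi^\infty$. For $k\in\{j-1,j\}$ consider the following full subcategories of comma categories in $\cD$, where $X\in\cA$ and $\sigma\in\Pi^\infty$:
\begin{align*}
\cK_k&=\{(X,\ W\colon X\to\emptyset):\hd W\leq k\},\\
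\cR_k&=\{(X,\sigma,\ V\colon X\to\sZ_\sigma):\hd(h_\sigma V)\leq k\},\\
\cO_k&=\{(X,\sigma,\ U\colon X\to\sO_\sigma):\hd U\leq k\}.
\end{align*}
We have $|\cK_k|=G_k(\emptyset)$. Define $\rho\colon\cR_k\to\cK_k$ and $\Psi\colon\cR_k\to\cO_k$ by
\[
\rho(X,\sigma,V)=(X,h_\sigma V),\qquad \Psi(X,\sigma,V)=\big(X\sqcup\sI_\sigma,\ \sigma,\ g_\sigma\circ(V\sqcup\sI_\sigma)\big).
\]
The constant function $\sigma=*$ gives a section $\iota$ of $\rho$.

Geometrically, an object of $\cR_k$ is a cobordism $W=h_\sigma V$ with disjoint systems of $n(t)$ cuts, for $t\in T(\sigma)$. Each cut comes with a path from its induced structure to the standard one. The functor $\Psi$ acts on a system according to its state $\sigma(t)$:
\begin{itemize}
\item in state $0$ it does nothing;
\item in state $1$ it removes the cuts, makes the new faces incoming, and adds a disjoint cylinder on $Z_t$;
\item in state $2$ it removes the cuts and makes the new faces outgoing.
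\end{itemize}
So by Corollary \ref{cor:cut} it does land in $\cO_k$.

Call a system in $W$ \emph{complete} if removing it leaves a cobordism on $X$ with $\hd\leq j-1$. Let $\cR^c_k\subset\cR_k$ be the full subcategory where every system is complete and at least one is in state $2$. Removing such a system first, and then applying Corollary \ref{cor:cut} to the other cuts, shows that
\begin{equation}\label{eq:improve}
\Psi(\cR_j^c)\subset\cO_{j-1}.
\end{equation}

\emph{Claim 1: $|\Psi\iota|\colon|\cK_k|\to|\cO_k|$ is $\pi_*$-injective.} Taking the colimit over one copy of $\Pi$ at a time gives
\begin{equation}\label{eq:O}
|\cO_k|\simeq\colim_\sigma G_k(\sO_\sigma)\simeq\colim_{t\to\infty}G_k(Z_1\sqcup\cdots\sqcup Z_t).
\end{equation}
The maps in the last colimit are induced by the $c_{Z_t}$, and $|\Psi\iota|$ is the map from the initial term $G_k(\emptyset)$. The map from this term to each finite stage has a left inverse by Lemma \ref{lem:duality}.

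\emph{Claim 2: $\rho$ induces equivalences $|\cR_k|\to|\cK_k|$ and $|\cR_k^c|\to|\cK_k|$.} Both functors are cartesian fibrations, with lifts given by precomposition, so it suffices to show that their fibres are contractible. The fibre of the second over $(X,W)$ has classifying space $\colim_\sigma\mathcal E_{T(\sigma)}$. Here $\mathcal E_t$ is the space of complete systems of $n(t)$ cuts in $W$, with paths of structures, and $\sigma$ runs over those functions which take the value $2$.

The functor $\sigma\mapsto T(\sigma)$, to non-empty finite sets under reverse inclusion, is also a cartesian fibration: one extends $\sigma$ by $0$. Its fibres are contractible. Indeed, if $\sigma^+$ is obtained by replacing each $0$ by $1$, then $\sigma\leq\sigma^+\geq(2,\ldots,2)$ is a contraction. This functor is therefore cofinal, and the colimit is $\colim_{T\neq\emptyset}\mathcal E_T$.

The $j$-handles of a handle decomposition of $W$ form a complete system. As $B$ is connected they admit paths of structures, after reflecting some of them if necessary. By the choice of $n$, the space $\mathcal E_t$ is thus non-empty for infinitely many $t$, and Theorem \ref{thm:contractible} applies. For $\cR_k$ the same reduction gives a colimit over all finite sets $T$, including the terminal object $T=\emptyset$ where the value is a point. This proves Claim 2.

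\emph{Conclusion.} By \eqref{eq:improve} there are maps
\[
|\cR_{j-1}^c|\longrightarrow|\cR_j^c|\xrightarrow{\ \Psi\ }|\cO_{j-1}|\longrightarrow|\cO_j|.
\]
By the two claims, each composite of two consecutive maps is $\pi_*$-injective, and the first map is equivalent to $G_{j-1}(\emptyset)\to G_j(\emptyset)$. This gives the first assertion. If $f=\id$ then $G_{j-1}(Y)$ is the colimit of a representable functor for each $Y\in\cA$, so $|\cO_{j-1}|\simeq *$ by \eqref{eq:O}. This gives the second.
\end{proof}

\begin{cor}\label{cor:morphisms}
For $3\leq j\leq N$ the map $|\cC^{j-1,j-1}|\to|\cC^{j,j-1}|$ is an equivalence.
\end{cor}
\begin{proof}
By Lemma \ref{lem:duality} and Proposition \ref{prop:morphisms} every $G^{\id}_j(Y)$ is contractible, so Quillen's Theorem A applies.
\end{proof}

\section{Stabilisation of handlebodies}\label{sec:two}

From now on $M$ is a connected manifold of dimension $d\geq 6$, and $\xi=TM\oplus\R$, so that $N=d+1$. We put $\cA=\cC^{2,2}$, and for $X\in\cA$ we write
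\[
\cM_k(X)=\cC^k(X,\emptyset),\qquad\cM'_k(X)=(\cC')^k(sX,\emptyset).
\]
For $k\geq2$ these are functors on $\cA^{\mathrm{op}}$, and $s\colon\cM_k\to\cM_k'$ is a natural transformation.

\subsection{A contractible colimit}

\begin{lem}\label{lem:destab}
For $k\leq 3$ the map $\cM_k(X)\to\cM_k'(X)$ is surjective on components. Every object of $(\cC')^{2,2}$ is isomorphic to $sY$ for some $Y\in\cA$.
\end{lem}
\begin{proof}
Suppose that $\hd W\leq 3$, and that a handle of index $i\leq 3$ is attached to $W\times J$. Both $\partial_1W\to W$ and $\partial_1(W\times J)\to W$ are $3$-connected, so by general position the attaching sphere is isotopic into $\partial_1W\times 0$. Its normal framing destabilises, as $\pi_{i-1}(S^{N-i})=0$. So the result is again a product with $J$.

By induction the underlying manifold of any point of $\cM'_k(X)$ is $W\times J$ with $\hd W\leq k$. Its structure destabilises relative to $X$, because $\mathrm O(N+1)/\mathrm O(N)$ is $3$-connected. The same argument applies to objects.
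\end{proof}

The next statement is all that we will use from Sections \ref{sec:cuts} and \ref{sec:surgery}.

\begin{prop}\label{prop:colim}
Both $\colim_{\cA^{\mathrm{op}}}\cM_2$ and $\colim_{\cA^{\mathrm{op}}}\cM_2'$ are contractible.
\end{prop}
\begin{proof}
The functor $\cM_2$ is representable. In the notation of Section \ref{sec:morphisms}, with $j=3$, the second colimit is $G_2^s(\emptyset)$. By Proposition \ref{prop:morphisms} it suffices to show that $G_3^s(\emptyset)$ is contractible.

We claim that $G^s_3$ inverts every morphism of $(\cC')^{3,2}$. By Lemma \ref{lem:destab} we need only consider morphisms $V\colon sY_0\to sY_1$. By Lemma \ref{lem:duality} we may replace $V$ by $b_{Y_1}Vc_{Y_0}$, and so assume that $V\in\cM_3'(\emptyset)$. Disjoint union makes $G_3^s(\emptyset)$ an $H$-space, on which $V$ acts as multiplication by the point $(\emptyset,V)$. By Lemma \ref{lem:destab} this point comes, up to homotopy, from the contractible space $G_3^{\id}(\emptyset)$. It therefore lies in the component of the unit, which proves the claim.

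By Quillen's Theorem B, $G_3^s(\emptyset)$ is the fibre of $|\cC^{2,2}|\to|(\cC')^{3,2}|$. This map is an equivalence by Theorem \ref{thm:surgery} and Lemma \ref{lem:genauer}.
\end{proof}

\subsection{Self-embeddings}\label{sec:selfemb}
For $W_0,W_1\in\cM_2(X)$, consider the space of embeddings $W_0\to W_1$ relative to $X$, equipped with a path from the induced structure on $W_0$ to the given one. By immersion theory, the analogous space of immersions is equivalent to the space of maps $W_0\to W_1$ under $X$ and over $M$. The map from the first space to the second is a base change of $\Emb\to\Imm$, so is $(d-4)$-connected by (R3). The maps $\partial_1W_i\to W_i$ are $2$-connected. Hence, by the $s$-cobordism theorem, an embedding has complement a trivial cobordism if and only if it is a simple homotopy equivalence.

If $sW_0\simeq sW_1$ then there is such a simple homotopy equivalence, and so $W_0\simeq W_1$. With Lemma \ref{lem:destab} this shows that
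\begin{equation}\label{eq:pi0}
\pi_0\cM_2(X)\longrightarrow\pi_0\cM_2'(X)\quad\text{is a bijection.}
\end{equation}

Now fix $W\in\cM_2(X)$ and put $P=\partial_1W$. Gluing trivial cobordisms onto $P$ gives a square
\begin{equation}\label{eq:square}
\begin{gathered}
\xymatrix{BC(P)\ar[r]\ar[d]&\cM_2(X)\ar[d]^s\\ BC(P\times J)\ar[r]&\cM_2'(X).}
\end{gathered}
\end{equation}
Precomposition with a morphism $V$ of $\cA$ maps the square for $W$ to the square for $WV$. On the left-hand column it is induced by the inclusion $\partial_1W\subset\partial_1(WV)$. Let $F$ and $F'$ be the horizontal fibres of \eqref{eq:square}, over $W$ and $sW$ respectively.

\begin{lem}\label{lem:square}
The map $F\to F'$ is $(d-4)$-connected.
\end{lem}
\begin{proof}
Put $P'=\partial_1(W\times J)=P\times J\cup W\times\partial J$, and let $F''$ be the fibre of $BC(P')\to\cM'_2(X)$ over $sW$. Let $H$ be the space of simple self-equivalences of $W$ under $X$ and over $M$. By isotopy extension, $F$ and $F''$ are the spaces of structured self-embeddings of $W$ and of $W\times J$ with trivial complement. So there are maps
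\[
F\longrightarrow F'\longrightarrow F''\longrightarrow H,
\]
where $F\to H$ is $(d-4)$-connected and $F''\to H$ is $(d-3)$-connected.

The fibre of $F'\to F''$ is $C(P')/C(P\times J)\simeq\CE(W\times\partial J,P')$. Here $P'$ has dimension $d+1$, and $W\times\partial J$ has handle dimension $\leq 2$ relative to $\partial P'$. This space is therefore $(d-4)$-connected by (R4). Thus $F'\to H$ is $(d-3)$-connected, and the lemma follows.
\end{proof}

For a $d$-manifold $P$, and for $W$ as above, we write
\[
\Phi_q(P)=\pi_q(BC(P\times J),BC(P)),\qquad\Theta(W)=\pi_{d-3}(F',F).
\]
By Lemma \ref{lem:square} there are bijections
\begin{equation}\label{eq:iso}
\Phi_q(\partial_1W)\xrightarrow{\ \cong\ }\pi_q(\cM_2'(X),\cM_2(X),W)\qquad\text{for }1\leq q\leq d-4,
\end{equation}
and there is an exact sequence
\begin{equation}\label{eq:exact}
\Theta(W)\longrightarrow\Phi_{d-3}(\partial_1W)\longrightarrow\pi_{d-3}(\cM_2'(X),\cM_2(X),W)\longrightarrow 0.
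\end{equation}

\subsection{Comparison with $M$}
Extension by the identity makes $\Phi_q$ functorial for isotopy classes of codimension zero embeddings. By a \emph{skeleton} $P_0\subset P$ we mean the union of the handles of index $\leq 2$ in a handle decomposition of $P$.

\begin{lem}\label{lem:tau}
Let $1\leq q\leq d-3$. Then $\Phi_q(P)$ is an abelian group for each $d$-manifold $P$. For structured $P$ there are homomorphisms
\[
\tau_P\colon\Phi_q(P)\longrightarrow\Phi_q(M)
\]
which are compatible with all embeddings that preserve the structures up to homotopy. If $M_0\subset M$ is a skeleton with its tautological structure, then $\tau_{M_0}$ is an isomorphism.
\end{lem}
\begin{proof}
Let $P_0\subset P$ be a skeleton, with closed complement $Q$. This has handle dimension $\leq d-3$ relative to $\partial P$, and there is a fibre sequence $C(P_0)\to C(P)\to\CE(Q,P)$. Its base is connected by (R4), and the stabilisation map of the base is $(d-2)$-connected by (R6). So $\pi_0C(P_0)\to\pi_0C(P)$ is onto and $\Phi_q(P_0)\to\Phi_q(P)$ is bijective.

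By general position $P$ contains two disjoint skeleta, and concordances with disjoint supports commute. So $\pi_0C(P)$ is abelian and acts trivially on $\Phi_q(P)$, and likewise $\pi_0C(P\times J)$ is abelian. It follows that $\Phi_1(P)$ and $\Phi_2(P)$ are abelian groups too.

The structure on $P_0$ destabilises, uniquely up to homotopy, to a bundle map $TP_0\to TM$. As $d\geq 6$, immersion theory and (R3) show that this is induced by a unique isotopy class of embeddings $P_0\to M$. Define $\tau_P$ to be the composite $\Phi_q(P)\cong\Phi_q(P_0)\to\Phi_q(M)$.

A structure-preserving embedding $P\to R$ can be isotoped to carry $P_0$ into any given skeleton $R_0$. The two resulting embeddings $P_0\to M$ are isotopic, by uniqueness. This proves compatibility, and also independence of the choice of $P_0$. The last assertion is clear from the definition.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

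\subsection{Smooth concordances: Theorem \ref{thm:B}}

\begin{prop}\label{prop:induction}
Let $1\leq q\leq d-3$, and suppose that $\Phi_i(P)=0$ for all $1\leq i<q$ and all $d$-manifolds $P$. If $q=d-3$, suppose also that the composite
\begin{equation}\label{eq:obstruction}
\Theta(W)\longrightarrow\Phi_{d-3}(\partial_1W)\xrightarrow{\ \tau\ }\Phi_{d-3}(M)
\end{equation}
vanishes for all $X\in\cA$ and $W\in\cM_2(X)$. Then $\Phi_q(M)=0$.
\end{prop}
\begin{proof}
By \eqref{eq:pi0} and \eqref{eq:iso}, the groups $H_i(\cM_2'(X),\cM_2(X))$ vanish for $i<q$. The spectral sequence for the homology of a colimit, together with Proposition \ref{prop:colim}, then gives
\begin{equation}\label{eq:zero}
\colim_{X\in\cA^{\mathrm{op}}}H_q(\cM_2'(X),\cM_2(X))\cong H_q\big(\colim\cM_2',\colim\cM_2\big)=0,
\end{equation}
where the first colimit is taken in abelian groups. We will map it onto $\Phi_q(M)$.

By \eqref{eq:iso}, or by \eqref{eq:exact} and the hypothesis, $\tau_{\partial_1W}$ induces a map
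\[
\tau_W\colon\pi_q(\cM_2'(X),\cM_2(X),W)\longrightarrow\Phi_q(M).
\]
An element of $\pi_1(\cM_2(X),W)$ is represented by a diffeomorphism $\varphi$ of $W$ which preserves the structure up to homotopy, and which we may take to be a product near $\partial_1W$. On concordances supported in this collar, conjugation by $\varphi$ is the map induced by $\varphi|_{\partial_1W}$. So $\tau_W$ is invariant under $\pi_1(\cM_2(X),W)$, by Lemma \ref{lem:tau}. For $q\geq 2$ the relative Hurewicz theorem, applied to each component, now gives a homomorphism
\[
\tau_X\colon H_q(\cM_2'(X),\cM_2(X))\longrightarrow\Phi_q(M).
\]
For $q=1$ we argue directly. By \eqref{eq:iso} each element of $\pi_1(\cM'_2(X),sW)$ has the form $c\cdot s(\varphi)$, with $c\in\pi_0C(\partial_1W\times J)$ well defined in $\Phi_1(\partial_1W)$. By the invariance just shown, $c\cdot s(\varphi)\mapsto\tau(c)$ is a homomorphism. It kills $\pi_1(\cM_2(X),W)$, and so again defines $\tau_X$.

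By naturality of \eqref{eq:square} and Lemma \ref{lem:tau}, the maps $\tau_X$ are compatible with the morphisms of $\cA$. They therefore define a homomorphism from the group \eqref{eq:zero} to $\Phi_q(M)$. It is surjective, as one sees by taking $X$ to be a skeleton $M_0$ and $W=M_0\times I$. Hence $\Phi_q(M)=0$.
\end{proof}

The connected $d$-manifold $M$ was arbitrary, and $\Phi_q$ takes disjoint unions to products. By induction on $q$ we obtain $\Phi_q(P)=0$ for all $q\leq d-4$ and all $d$-manifolds $P$. So $C(P)\to C(P\times J)$ is $(d-5)$-connected, which is the smooth case of Theorem \ref{thm:B}.

\subsection{The last degree: Theorem \ref{thm:C}}\label{sec:last}
By Proposition \ref{prop:induction}, the following lemma raises the connectivity to $d-4$. The point is that $\Theta(W)$ is generated by classes supported near the $2$-handles and a graph, and that there the $2$-handles can be cancelled.

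\begin{lem}
The composite \eqref{eq:obstruction} is zero.
\end{lem}
\begin{proof}
Let $V\subset W$ be the union of the collar and the handles of index $\leq 1$. Choose a graph in $\partial_1V$ which contains the attaching circles of the $2$-handles and whose inclusion is $1$-connected, and let $Y$ be a regular neighbourhood of it. Then $W=UV$, where $V\colon X\to Y$ lies in $\cA$ and $U\in\cM_2(Y)$ consists of $Y\times I$ and the $2$-handles. The inclusion $U\to W$ is $1$-connected.

Delete from the graph one edge of each attaching circle, and let $Y_0\subset Y$ be a neighbourhood of what remains. Regard $Y\times I$ as a morphism $V_0\colon Y_0\to Y$ of $\cA$. It has a $1$-handle for each deleted edge, and these cancel the $2$-handles of $U$. So $UV_0$ is a trivial cobordism. For a trivial cobordism $F$ and $F'$ are contractible, and hence $\Theta(UV_0)=0$. By naturality, \eqref{eq:obstruction} vanishes for $U$. It now suffices to show that $\Theta(U)\to\Theta(W)$ is surjective.

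The maps in the proof of Lemma \ref{lem:square} give natural exact sequences
\begin{gather*}
\pi_{d-2}(F'',F')\longrightarrow\Theta(W)\longrightarrow\pi_{d-3}(F'',F)\longrightarrow0,\\
\pi_{d-2}(H,F'')\longrightarrow\pi_{d-3}(F'',F)\longrightarrow\pi_{d-3}(H,F)\longrightarrow 0.
\end{gather*}
So it is enough to prove surjectivity for the three groups $\pi_{d-3}(H,F)$, $\pi_{d-2}(H,F'')$ and $\pi_{d-2}(F'',F')$.

The first two are the groups $\pi_{n-4}(\Imm,\Emb)$ for $W$ and for $W\times J$, where $n$ is the dimension. By (R3) they are generated by finger moves along arcs joining the cores of $2$-handles. Every such arc is homotopic into $U$, so these generators come from $U$.

The third is $\pi_{N-4}(C(P')/C(P\times J))$. Put $P'_U=\partial_1(U\times J)$ and $R=P\times J\cup U\times\partial J$, so that $P'_U\subset R\subset P'$. Let $Q$ be the union of the cores of the $2$-handles of $U\times\partial J$. The map in question is induced by
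\[
\CE(Q,P'_U)\longrightarrow\CE(Q,R)\simeq C(R)/C(P\times J)\longrightarrow C(P')/C(P\times J).
\]
The space $C(P')/C(R)$ consists of concordance embeddings of handles of index $\leq1$, so is $(N-4)$-connected by (R4). Hence the second map is onto on $\pi_{N-4}$.

By (R4) there is also a $(2N-8)$-connected map $\CE(Q,R)\to\prod\Omega^2\CE(*,R)$, with one factor for each disc of $Q$, and compatibly for $P'_U$. As $N-4<2N-8$, it remains to see that $\pi_{N-2}\CE(*,P'_U)\to\pi_{N-2}\CE(*,R)$ is onto. Now $\CE(*,R)$ is a space of embedded arcs in the $(N+1)$-manifold $R\times I$, with one end free to move in $R\times1$. The corresponding space of immersed arcs is equivalent to $\Omega S^N$, so is $(N-2)$-connected. By (R3) the group $\pi_{N-2}\CE(*,R)$ is therefore generated by finger moves of the arc across itself, along loops in $R$. These come from $P'_U$, because $P'_U\to R$ agrees with $U\to W$ on fundamental groupoids.
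\end{proof}

\subsection{Homeomorphism groups: Theorem \ref{thm:A}}

\begin{prop}\label{prop:top}
Let $d\geq 6$. Suppose that the smooth stabilisation map is $\phi$-connected for all manifolds of dimension $\geq d$. Then so is the topological stabilisation map for these manifolds, and the conclusions of Theorem \ref{thm:A} hold for $0<k\leq\phi$.
\end{prop}
\begin{proof}
The first deduction is due to Burghelea--Lashof \cite{BL}. Let $M$ have dimension $n\geq d$, and use the notation of (R9). Topological concordances of a disc form a contractible group, so $\Omega^n\mathcal F_n\to\Omega^{n+1}\mathcal F_{n+1}$ is the $(\phi+1)$-connected map $BC(D^n)\to BC(D^{n+1})$. As $\mathcal F_n$ and $\Omega\mathcal F_{n+1}$ are $n$-connected, the map between them is $(n+\phi+1)$-connected. So the map of section spaces over $M$ is $(\phi+1)$-connected, and hence so is $BC^{\Top}(M)\to BC^{\Top}(M\times J)$.

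Put $\mathbb T=S^1\times D^{d-1}$. Its group of block homeomorphisms is contractible \cite[Corollary 2.3]{Burghelea}. So (R10) gives a $(\phi+1)$-connected map
\[
B\Top_\partial(\mathbb T)\longrightarrow\Omega^\infty\big(\Sigma^{-1}(\NA(*)\vee\NA(*))_{hC_2}\big)\simeq\Omega^{\infty+1}\NA(*).
\]
This gives the first isomorphism of Theorem \ref{thm:A}. The $p$-local statement follows from the last part of (R10).

Smoothing theory gives a fibre sequence, whose fibre is taken to be a union of components,
\[
\Map_*(\mathbb T/\partial\mathbb T,\tfrac{\Top(d)}{\mathrm O(d)})\longrightarrow B\Diff_\partial(\mathbb T)\longrightarrow B\Top_\partial(\mathbb T).
\]
An embedding $\mathbb T\subset D^d$ and passage to the universal cover give a map
\[
B\Diff_\partial(\mathbb T)\to B\Diff_\partial(D^d)\times B\Diff_\partial(\R\times D^{d-1})\simeq\Omega_0^d\tfrac{\Top(d)}{\mathrm O(d)}\times\Omega_0^{d-1}\tfrac{\Top(d)}{\mathrm O(d)},
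\]
where the equivalence is by smoothing theory and the Alexander trick. On the fibre this map is induced by the equivalence $S^d\vee S^{d-1}\to\mathbb T/\partial\mathbb T$ formed from the collapse map and a meridian disc. So the long exact sequence splits, which gives the second isomorphism.

Finally, $A(*)$ has finitely generated homotopy groups \cite{Dwyer}, and the groups of homotopy spheres are finite. By (R10) for the disc, $\pi_i(\Omega^d\frac{\Top(d)}{\mathrm O(d)})$ is thus finitely generated for $i\leq\phi$.
\end{proof}

Taking $\phi=d-5$ completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}, and taking $\phi=d-4$ proves the first part of Theorem \ref{thm:C}.

For the second part, $\pi_{d-3}(B\Diff_\partial(\mathbb T))$ has infinite rank \cite{BG} while $\NA(*)$ is rationally trivial. So Theorem \ref{thm:A} fails for $k=d-3$. If stabilisation were $(d-3)$-connected for all $d$-manifolds, then by the first part of Theorem \ref{thm:C} we could take $\phi=d-3$ in Proposition \ref{prop:top}, which is a contradiction.\qed

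\appendix
\section{Recollections on disjunction and concordances}\label{sec:recall}

\subsection{Cobordisms and handles}\mbox{}

\smallskip\noindent\textbf{(R1)} The Pontrjagin--Thom construction gives an equivalence of loop spaces $\Omega|\cC|\to\Omega^\infty\Sigma^\infty B_+$ \cite{Genauer}. On disjoint unions of discs it is the Barratt--Priddy--Quillen--Segal map, so the group completion of the inclusion of discs is inverse to it; compare \cite{RS}.

\smallskip\noindent\textbf{(R2)} If $W$ is an $N$-dimensional cobordism and $(W,\partial_1W)$ is $r$-connected with $r\leq N-4$, then $W$ can be built on $\partial_1W$ from handles of index $>r$ \cite{Wall}. Thus for $k\geq3$ we have $\hd W\leq k$ if and only if $(W,\partial_1W)$ is $(N-k-1)$-connected.

\subsection{Embeddings}
Let $K,Q_1,\ldots,Q_r$ be disjoint compact submanifolds of an $n$-manifold $R$. Suppose that they have handle dimensions at most $p,q_1,\ldots,q_r\leq n-3$ relative to their intersections with $\partial R$, on which all embeddings are fixed. Put $\Sigma=\sum_i(n-q_i-2)$ and $R_S=R\setminus\bigcup_{i\in S}Q_i$. We write $\CE(K,R)$ for the space of concordance embeddings $K\times I\to R\times I$.

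\smallskip\noindent\textbf{(R3)} The map $\Emb(K,R)\to\Imm(K,R)$ is $(n-2p-1)$-connected. If $n-2p\geq 3$ then $\pi_{n-2p}(\Imm,\Emb)$ is generated by \emph{finger moves}, which push a piece of a $p$-cell of the spine along an arc and through a $p$-cell. Up to sign such a class depends only on the homotopy class of the arc. This is general position: a generic $(n-2p)$-parameter family has finitely many double points on the spine, all between interior points of $p$-cells, and each contributes one finger move (see \cite{Dax} for much more). The same argument applies to the arcs in $R\times I$ which make up $\CE(*,R)$.

\smallskip\noindent\textbf{(R4)} The $r$-cube $\CE(K,R_\bullet)$ is $(n-p-2+\Sigma)$-cartesian \cite[Theorem D]{Goo90}. For $r=1$ this is Morlet's lemma. The space $\CE(K,R)$ is $(n-p-3)$-connected; that it is connected is Hudson's theorem. For a neat disc there is a $2(n-p-2)$-connected map $\CE(D^p,R)\to\Omega\CE(D^{p-1},R)$, natural in $R$. See \cite[Sections 1 and 2]{GKK} for these formulations.

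\smallskip\noindent\textbf{(R5)} For $r\geq 1$ the $r$-cube $\Emb(K,R_\bullet)$ is $(1-p+\Sigma)$-cartesian \cite[Theorem A]{GK}.

\smallskip\noindent\textbf{(R6)} The stabilisation map $\CE(K,R)\to\CE(K\times J,R\times J)$ is $(2n-p-5)$-connected \cite[Theorem A]{GKK}.

\subsection{Cubes and flag complexes}\mbox{}

\smallskip\noindent\textbf{(R7)} We use the following facts from \cite[1.6, 1.8, 1.18, 2.3]{Goo92}. A map of cubes $\mathcal X\to\mathcal Y$ is $k$-cartesian if and only if the cube of fibres over each point of the initial vertex of $\mathcal Y$ is. If the map and $\mathcal Y$ are $k$-cartesian then so is $\mathcal X$. Composites of $k$-cartesian maps of cubes are $k$-cartesian. A strongly cocartesian cube whose initial edges are $k_i$-connected is $(1+\sum(k_i-1))$-cartesian.

\smallskip\noindent\textbf{(R8)} Let $X_\bullet$ be a non-empty semi-simplicial space in which $X_1\subset X_0^2$ is open and $X_p$ is the space of $(v_0,\ldots,v_p)$ with $(v_a,v_b)\in X_1$ for all $a<b$. Suppose that for any finite set of vertices $v_i$ there is a vertex $v$ with all $(v_i,v)\in X_1$. Then the realisation of $X_\bullet$ is contractible \cite[Theorem 6.2]{GRW}.

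We also use Quillen's Theorems A and B for $\infty$-categories, and the fact that a cartesian fibration with contractible fibres is cofinal; see \cite{Quillen} and \cite[Section 4.1.3]{Lurie}.

\subsection{Smoothing theory and $A$-theory}\mbox{}

\smallskip\noindent\textbf{(R9)} For $n\geq 5$ the fibre $\mathcal F_n$ of $\frac{\Top(n)}{\mathrm O(n)}\to\frac{\Top(n+1)}{\mathrm O(n+1)}$ is $n$-connected. For a smooth $n$-manifold $M$, the fibre of $BC(M)\to BC^{\Top}(M)$ is the space of sections, relative to $\partial M$, of a bundle with fibre $\mathcal F_n$. On it, stabilisation is induced by a fibrewise map $\mathcal F_n\to\Omega\mathcal F_{n+1}$ \cite{KS,BL}.

\smallskip\noindent\textbf{(R10)} In either the smooth or the topological category, suppose that the stabilisation maps of all $M\times J^i$ are $\phi$-connected. Then there is a $(\phi+1)$-connected map from the space of block automorphisms of $M$ modulo automorphisms to $\Omega^\infty(\mathrm H^s(M)_{hC_2})$ \cite[Theorem A]{WW88}. Here $\mathrm H^s(M)$ is the $0$-connected cover of the desuspended Whitehead spectrum \cite{WJR}. The topological Whitehead spectrum of $S^1$ is $\NA(*)\vee\NA(*)$, and the involution interchanges the summands \cite{HKVWW}; see also \cite{WW01}. Localised at a prime $p$, the spectrum $\NA(*)$ is $(2p-3)$-connected and its next homotopy group is $\bigoplus_{a>0}\Z/p$ \cite{GKM,Hesselholt}.

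\end{document}
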